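\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Hs}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
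\newtheorem{remark}[proposition]{Remark}
\begin{document}
\title{Localization of Random Stepped Surfaces in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Uniformly random tilings of space by four types of rhombohedra are the three-dimensional counterpart of random lozenge tilings. We prove that at almost every slope their height function has bounded variance, and that the tiling has a dense set of Bragg peaks.

The result holds for every integer-valued height function on $\Z^3$ with convex interactions, at every temperature. This establishes Sheffield's localization conjecture in three dimensions for almost every slope. For interactions of at most quadratic growth, such as those of the solid-on-solid and discrete Gaussian models, we prove it in all dimensions $d\ge3$. The proof uses no exact formulas, no reflection positivity and no small parameter.
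\end{abstract}

\maketitle

\section{Introduction}

A lozenge tiling is the projection of a stepped surface in $\R^3$. The same construction one dimension higher \cite{LMN}, \cite{Lam} gives tilings of $\R^3$ by rhombohedra. We study the translation invariant states of these tilings and of more general random height functions. Precise statements are given in \S\ref{sec:model}.

\subsection{Planar tilings}

In the plane, determinantal formulas describe the ergodic Gibbs measure of each slope \cite{KOS}. Petrov \cite{Pet} proved that these measures are the local limits of tilings of a class of polygons with arbitrarily many sides, and Aggarwal \cite{Agg} proved this for general domains. See \cite{AH} for the edge statistics and \cite{Hu} for the global fluctuations. At every non-frozen slope the planar state is mixing, and the variance of its height differences grows logarithmically.

\subsection{Higher dimensions}

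No such formulas are known for $d\ge3$, and the opposite behavior is expected. Sheffield \cite[\S10.2.2]{Sh} conjectured that integer-valued height functions with convex interactions are localized at all slopes. For tilings with an irrational slope, localization means quasiperiodic long-range order that is produced by entropy alone. This is the prediction of the random tiling theory of quasicrystals \cite{Hen}, which is supported by simulations \cite{Tang}.

At zero slope, localization is known for several models, for example the discrete Gaussian model \cite{GM}, the solid-on-solid model \cite{BFL}, and Lipschitz functions in high dimension \cite{Pel}. The closest earlier work is that of Adhikari, Gheissari and Peled \cite{AGP}, to which we also refer for the history and a few further special cases. They prove the conjecture when two coordinates of the slope vanish and the interactions in these two directions are even and at low temperature. We treat almost every slope, with no assumption on symmetry or temperature.

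\subsection{Technique of the present paper}

We observe block averages of the height through Gaussian noise, and bound the variance that is revealed each time the precision of the observation doubles. There are three steps.

First, lattice translations shift a surface of irrational slope by a dense set of amounts. We use this to show that the observation is close in relative entropy to a real-valued field whose potential is \emph{convex} and submodular (\S\S\ref{sec:strict}--\ref{sec:blocks}). Second, we show that for such fields in $d\ge3$ the revealed variance decays from one scale to the next (\S\ref{sec:convex}). Third, two copies of the surface can be coupled so that they rarely cross, and this controls what block averages do not see (\S\ref{sec:order}).

Several tools are borrowed. The observation process is Eldan's stochastic localization \cite{El}, in the form of F\"ollmer's process \cite{Leh}. Comparing covariance processes driven by one Brownian motion follows Eldan and Mikulincer \cite{EM}. Lemma \ref{lem:a} was suggested by the entropy inequality of Cover and Zhang \cite{CZ}, and Lemma \ref{lem:b} by the Helffer--Sj\"ostrand random walk \cite{NS}. Averaging a submodular function over shifts is the idea of the Lov\'asz extension \cite{Mur}. Cluster swapping, and the ordering of a state against its translates, come from \cite{Sh}; the latter goes back to Aubry--Mather theory. The coupling in \S\ref{sec:order} adapts the transport proof \cite{GRST} of the inequality of \cite{KL}.

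\section{Model and results}\label{sec:model}

\subsection{Height functions}

Fix $d\ge3$ and a finite set $\mathcal E\subset\Z^d\setminus\{0\}$ containing the standard basis $e_1,\dots,e_d$. For $e\in\mathcal E$, let $V_e\colon\Z\to\R\cup\{+\infty\}$ be convex, finite exactly on an interval $I_e$, and such that $V_e(k)\to\infty$ as $|k|\to\infty$. The energy of $h\colon\Z^d\to\Z$ is
\[
H(h)=\sum\nolimits_x\sum\nolimits_{e\in\mathcal E}V_e(h_{x+e}-h_x).
\]
The temperature is absorbed into the $V_e$. Throughout the paper we assume that
\begin{equation}\label{A}
\text{either $d=3$, or $V_e(k)\le C(1+k^2)$ for all $e$ and $k$.}
\end{equation}

\begin{definition}
A slope $\al\in\R^d$ is \emph{admissible} if $\inf I_e<\al\cdot e<\sup I_e$ for all $e\in\mathcal E$. It is \emph{Diophantine} if $\dist(m\al,\Z^d)\ge c\,m^{-2/5}$ for some $c>0$ and all integers $m\ge1$.
\end{definition}

Almost every $\al$ is Diophantine, by the Borel--Cantelli lemma. So is every $\al$ with algebraic coordinates such that $1,\al_1,\dots,\al_d$ are linearly independent over $\mathbb Q$ \cite{Sch}.

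Choose $\al_L\in L^{-1}\Z^d$ with $\al_L\to\al$. Consider the functions $h$ with $h_0=0$ for which
\[
\ph_x:=h_x-\al_L\cdot x
\]
is defined on the torus $G=(\Z/L\Z)^d$. Let $\Pp_L$ be the probability measure on them proportional to $e^{-H(h)}$, where $x$ in $H$ runs over $G$.

\subsection{Stepped surfaces}

A stepped surface in $\R^4$ is the boundary of the stack of unit cubes indexed by a nonempty proper down-set $\Pi\subset\Z^4$. Its projection along $(1,1,1,1)$ is a tiling of $\R^3$ by four types of rhombohedra. Put $h_x=-\max\{k\colon(x,0)+k(1,1,1,1)\in\Pi\}$. This identifies stepped surfaces with the functions on $\Z^3$ whose increments along $e_1,e_2,e_3$ and $e_1+e_2+e_3$ lie in $\{0,1\}$. Thus the uniform measure on tilings is the model above with these four vectors, $I_e=\{0,1\}$, and $V_e=0$ on $I_e$. A slope is admissible when $\al_i>0$ and $\al_1+\al_2+\al_3<1$. In dimension two this construction gives lozenge tilings.

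\subsection{Localization and long-range order}

\begin{maintheorem}[Bounded fluctuations]\label{thm:1}
For every admissible Diophantine slope $\al$,
\[
\sup_{z\in\Z^d}\ \limsup_{L\to\infty}\ \E_L\,(h_z-h_0-\al\cdot z)^2<\infty .
\]
\end{maintheorem}

\begin{maintheorem}[Gibbs states and Bragg peaks]\label{thm:2}
For every admissible Diophantine slope $\al$ there is a Gibbs measure on functions $h\colon\Z^d\to\Z$ whose gradient is translation invariant and ergodic with slope $\al$, and for which
\[
\sup\nolimits_{z}\E\,(h_z-\al\cdot z)^2<\infty .
\]
For every integer $m\ne0$, some finite pattern of the gradient has a Bragg peak at $2\pi m\al$. That is, the spectral measure of its occurrences has an atom at this point of $(\R/2\pi\Z)^d$.
\end{maintheorem}

The first assertion of Theorem \ref{thm:2} says that $\al$ is localized in the sense of \cite{AGP}.

\begin{remark}
We do not prove the whole conjecture. Slopes that are not Diophantine, including rational ones, are not covered. For $d\ge4$, neither are interactions that violate \eqref{A}. This assumption enters only in Lemma \ref{lem:surgery}.
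\end{remark}

\subsection{Notation}

We put $n=L^d$, take $L$ large, and write $\al$ for $\al_L$ in formulas on $G$. The symbol $|\cdot|$ is the Euclidean norm on $\R^G$ and the sup norm on sites and frequencies, and $\|\cdot\|$ is the Hilbert--Schmidt norm. Let $(\tau_vX)_x=X_{x+v}$. Let $X^\circ$ be the projection of $X$ onto the space $\Hs\subset\R^G$ of vectors with zero sum. The operator $A_w$ averages over the cube $x+[0,w)^d$. For a random field $F$, put
\[
\nn{F}=\limsup_{L\to\infty}\,(n^{-1}\E|F|^2)^{1/2},\qquad \vv(r)=\max_{|z|\le r}\nn{\tau_z\ph-\ph}^2 .
\]
We write $\Ent$ for relative entropy, $\hh$ for differential entropy, and $I$ for mutual information. Constants implicit in $\lesssim$ never depend on $L$ or on the scale $w$.

\section{Preliminaries}

\subsection{Folding}

A function $U$ is \emph{submodular} if $U(X\vee X')+U(X\wedge X')\le U(X)+U(X')$. For smooth $U$ this means $\partial_x\partial_yU\le0$ for $x\ne y$. The energy $H$ is submodular, bond by bond. Under a measure $e^{-U}$ with $U$ submodular, increasing functions are positively correlated and conditional laws are monotone in the conditioning (the FKG and Holley inequalities, see \cite{KR}).

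Let $f(t)=\dist(t,2\Z)$. The \emph{folding} of a pair $(X,X')$ is the pair $(Z,Z')$ defined coordinatewise by
\[
Z+Z'=X+X',\qquad Z-Z'=f(X-X').
\]

\begin{lemma}\label{lem:fold}
If $U$ is submodular and $U(X+1)=U(X)$, then $U(Z)+U(Z')\le U(X)+U(X')$.
\end{lemma}
\begin{proof}
The moves $(X,X')\mapsto(X\vee X',X\wedge X')$ and $(X,X')\mapsto(X\wedge(X'+1),(X-1)\vee X')$ preserve $X+X'$ and do not increase $U(X)+U(X')$. They replace $D=X-X'$ by $|D|$ and by $D\wedge(2-D)$, respectively. Finitely many such moves turn $D$ into $f(D)$.
\end{proof}

\subsection{A priori bounds}

\begin{lemma}\label{lem:apriori}
Under $\Pp_L$, the difference $\ph_z-\ph_0$ has mean zero and variance $\lesssim|z|$. The law of $h_z-h_0$ is log-concave on $\Z$.
\end{lemma}
\begin{proof}
The mean vanishes by translation invariance. We use the inequality of Klartag and Lehec \cite{KL}, \cite{HKS}: if nonnegative functions on $\Z^N$ satisfy $F_1(a)F_2(b)\le F_3(\lfloor\frac{a+b}2\rfloor)F_4(\lceil\frac{a+b}2\rceil)$ for all $a,b$, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$. By Lemma \ref{lem:fold} it applies to $e^{-H}$ restricted to given values of $h_z-h_0$. This gives log-concavity.

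The configuration $\lfloor\al\cdot x\rfloor$ has energy $O(n)$, and $V_e(k)\ge c|k|-C$. Summing over the increments along a spanning tree gives $\E\exp(\frac c2\sum_{x,i}|h_{x+e_i}-h_x|)\le e^{Cn}$. So nearest-neighbor increments have bounded first moment, and by log-concavity bounded variance.

Now reveal $h$ along a shortest path from $0$ to $z$, as in \cite{CEP}. By monotonicity and invariance under adding integers, the conditional mean of $h_z$ is a nondecreasing $1$-Lipschitz function of the last revealed value. Hence each martingale increment has bounded variance.
\end{proof}

We use two standard properties of a log-concave law on $\Z$ with variance $b^2$. Its tails around the mean are at most $Ce^{-c\la/(1+b)}$, and its atoms are at most $C/b$.

\begin{lemma}\label{lem:dense}
If $\al$ is Diophantine and $R$ is large, then $\{\al\cdot v\colon v\in\Z^d,\ |v|\le R\}$ meets every interval of length $R^{-2}$ in $\R/\Z$.
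\end{lemma}
\begin{proof}
Let $\chi\ge0$ be a smooth bump supported in $[-1,1]^d$, and let $F\ge0$ be a bump of height of order one rescaled to the interval. Expand $\sum_v\chi(v/R)F(\al\cdot v)$ in the Fourier series of $F$. The term $m=0$ has order $R^{d-2}$. For $0<|m|\le R^{9/4}$ we have $\dist(m\al,\Z^d)\gtrsim R^{-9/10}$, so these terms decay faster than any power of $R$ by Poisson summation. So does the sum of the remaining terms, by the decay of $\hat F$. Thus the sum is positive.
\end{proof}

\section{Decay of fluctuations for convex fields}\label{sec:convex}

\subsection{Formulation of the result}

In this section constants depend only on $d\ge3$.

\begin{definition}
A \emph{convex potential of level $T$} is a smooth submodular function $U$ on $\R^G$ which is invariant under translations of $G$ and under adding real constants, satisfies $\nabla^2U\le T$, and has $e^{-U}$ integrable on $\Hs$. We write $\mu_U$ for the probability measure on $\Hs$ proportional to $e^{-U}$.
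\end{definition}

The Hessian of such a $U$ is a weighted graph Laplacian, so $U$ is indeed convex.

Let $\zeta\in\Hs$ be a random vector with an exponential moment, and $\beta$ an independent Brownian motion in $\Hs$. The \emph{observation} of $\zeta$ is $y^\zeta_s=s\zeta+\beta_s$. Let $m^\zeta_s$ and $C^\zeta_s$ be the conditional mean and covariance of $\zeta$ given $y_s^\zeta$. It is standard that $B_s=y_s^\zeta-\int_0^sm^\zeta_r\,dr$ is a Brownian motion and that $dm^\zeta_s=C^\zeta_s\,dB_s$. For $s\in2^{\Z}$, put
\[
\kk(s)=n^{-1}\E|m_s^\zeta-m^\zeta_{s/2}|^2=n^{-1}\int_{s/2}^s\E\|C^\zeta_r\|^2dr .
\]
Arguments of $\kk$ are always powers of two.

\begin{proposition}\label{prop:convex}
There are constants $M\in2^{\mathbb N}$ and $C_*$ with the following property. Let $T=Mt_0$, $\ka\ge C_*\delta^2>0$ and $L\ge C_*/(\ka t_0)$. Suppose that
\begin{enumerate}[(i)]
\item $\Ent(\mathrm{law}(y^\zeta_T/T)\mid\mu_U)\le T\delta^2n$ for some convex potential $U$ of level $T$;
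\item $\sum_i\E|\tau_{e_i}\zeta-\zeta|^2\le\delta^2n$;
\item $\kk(s)\le\ka$ for $t_0\le s\le T$, and $\sum_{s\le t_0}s\,\kk(s)\le4\ka t_0$.
\end{enumerate}
Then $\kk(t_0)\le\ka/2$.
\end{proposition}

The rest of this section proves the proposition. We choose $M$ large first and $C_*$ afterwards. Implicit constants depend on neither, and we put $\La=\log M$.

\subsection{The process of a convex potential}

Replacing $U$ by $(1-c)U+cT|Y^\circ|^2/2$ with small $c$ changes the entropy in (i) arbitrarily little. So we may assume that $U$ is strongly convex on $\Hs$, at the cost of a factor $2$ in (i). Put $U_T=U$, and for $0<s<T$ put
\[
U_s(Y)=-\log\int_{\R^G}\exp\Big(-U(Y')-\frac{|Y-Y'|^2}{2(s^{-1}-T^{-1})}\Big)dY' .
\]
For $y\in\Hs$ let $\Phi_s(y)=|y|^2/2s-U_s(y/s)+c_s$. The constants $c_s$ can be chosen so that $e^{\Phi_s(y)}=\E e^{\Phi_T(y+\beta_{T-s})}$, and so that the extension to $s=0$ has $\Phi_0(0)=0$.

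Since $\Phi_T$ is convex, so is $\Phi_s$. Strong convexity of $U$ makes $\nabla^2\Phi_s$ bounded, by the Brascamp--Lieb inequality. The function $U_s$ is invariant under adding constants, and it is submodular by FKG. Therefore
\begin{equation}\label{P}
P_s(y):=1-s^{-1}\nabla^2U_s(y/s)\ \text{ is a symmetric stochastic matrix, and }0\le P_s(y)\le1 .
\end{equation}
On $\Hs$ it equals $s\nabla^2\Phi_s(y)$.

The \emph{process driven by} a Brownian motion $B$ in $\Hs$ is the solution of
\[
dy_s=\nabla\Phi_s(y_s)\,ds+dB_s,\qquad y_0=0 .
\]
This is F\"ollmer's process \cite{Leh}: $y_T/T$ has law $\mu_U$, and given $y_T$ the path is a Brownian bridge. Let $(\F_s)$ be the filtration of $B$, and write $m_s=\nabla\Phi_s(y_s)$, $C_s=\nabla^2\Phi_s(y_s)$, $P_s=P_s(y_s)$. It\^o's formula gives
\begin{equation}\label{sde}
dm_s=C_s\,dB_s,\qquad dP_s=s^{-1}(P_s-P_s^2)\,ds+d(\text{martingale}).
\end{equation}

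Let $B$ be a Brownian motion in a possibly larger filtration, and let $a$ be an adapted square integrable process in $\Hs$. Put $y^a_s=y_s+\int_0^sa_r\,dr$, and for $S\le T$ put
\[
\J_S(a)=\tfrac12\E\int_0^S|m_s+a_s-\nabla\Phi_s(y_s^a)|^2ds .
\]
This is nondecreasing in $S$.

\begin{lemma}\label{lem:J}
Let $\bar a=S^{-1}\int_0^Sa_s\,ds$ and $Y=y_S/S$. Then
\begin{equation}\label{Jid}
\J_S(a)=\E\big[U_S(Y+\bar a)-U_S(Y)-\nabla U_S(Y)\cdot\bar a\big]+\tfrac12\E\int_0^S|a_s-\bar a|^2ds .
\end{equation}
Both terms are nonnegative, and are expectations of convex functions of $a$. Moreover:
\begin{enumerate}[(a)]
\item If $a$ is a martingale with $da_s=\Gamma_s\,dB_s$, then $\int_0^{S/2}s\,\E\|\Gamma_s\|^2ds\le4\J_S(a)$.
\item If $4t\le S$, then $t^{-1}\int_t^{2t}\E\|P_s(y^a_s)-P_s\|^2ds\lesssim\J_S(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By It\^o's formula,
\begin{equation}\label{Jito}
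\J_S(a)=\tfrac12\E\int_0^S|m_s+a_s|^2ds-\E\Phi_S(y^a_S).
\end{equation}
Subtract the same identity for $a=0$. Since $m$ is a martingale, $\E\int_0^Sm_s\cdot a_s\,ds=S\,\E\,m_S\cdot\bar a$. Substituting the definition of $\Phi_S$ gives \eqref{Jid}. In case (a), the It\^o isometry shows that $\E\int|a_s-\bar a|^2ds=\int_0^Ss(1-s/S)\E\|\Gamma_s\|^2ds$.

For (b), let $N_s=\nabla\Phi_s(y_s^a)-m_s$ and $C^a_s=\nabla^2\Phi_s(y^a_s)$. We have $\E\int|a_s-N_s|^2ds=2\J_S$, and so $\E\int|N_s-\bar a|^2ds\le8\J_S$. Also
\[
dN_s=(C^a_s-C_s)\,dB_s+C^a_s(a_s-N_s)\,ds,\qquad 0\le C^a_s\le1/s .
\]
Thus, for $s_1\in[t/2,t]$ and $s_2\in[2t,4t]$,
\[
\int_t^{2t}\E\|C^a_s-C_s\|^2ds\lesssim\E|N_{s_2}-N_{s_1}|^2+\J_S/t .
\]
Averaging over $s_1$ and $s_2$ bounds the right-hand side by $C\J_S/t$.
\end{proof}

\subsection{Transfer of the hypotheses}

Frequencies $p$ range over $(2\pi/L)\Z^d$ modulo $2\pi$, and $\chi_p(x)=e^{\mathrm ip\cdot x}$. The matrix $\E P_s$ is translation invariant. Its eigenvalue $\pi_s(p)$ on $\chi_p$ is nondecreasing in $s$, by \eqref{sde}. Put
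\[
\bar P_t=t^{-1}\int_t^{2t}P_s\,ds,\qquad q_t(z)=\E\bar P_t(x,x+z),\qquad\hat q_t(p)=t^{-1}\int_t^{2t}\pi_s(p)\,ds .
\]
Then $q_t$ is a symmetric probability on $G$ with Fourier transform $\hat q_t$.

\emph{From now on suppose that $\kk(t_0)>\ka/2$.} Drive $y$ by the Brownian motion $B$ of the observation, and take $a=m^\zeta-m$, so that $y^a=y^\zeta$. By F\"ollmer's formula, $\frac12\E\int_0^T|m^\zeta_s|^2ds$ is the entropy of $y_T^\zeta$ relative to $\beta_T$. So \eqref{Jito} identifies $\J_T(a)$ with the entropy in (i), and Lemma \ref{lem:J}(a) gives
\begin{equation}\label{transfer}
\int_0^{T/2}s\,\E\|C^\zeta_s-C_s\|^2ds\le8T\delta^2n\le(8M/C_*)\,\ka t_0n .
\end{equation}
Hence, for large $C_*$ and $t_0\le s\le T/2$,
\begin{equation}\label{hyp}
\int_0^{t_0}r\,\E\|C_r\|^2dr\lesssim\ka t_0n,\quad\int_{s/2}^s\E\|C_r\|^2dr\lesssim\ka n,\quad\int_{t_0/2}^{t_0}\E\|C_r\|^2dr\ge\frac{\ka n}4 .
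\end{equation}
Next, $\E C_s^\zeta\le\mathrm{Cov}(\zeta)$. By (ii), the trace of $\mathrm{Cov}(\zeta)$ over the frequencies $|p|>1/M$ is $\lesssim M^2\delta^2n$. Together with \eqref{transfer} this yields, for $t_0\le t\le T/4$,
\begin{equation}\label{conf}
\#\{p\colon|p|>1/M,\ \hat q_t(p)\ge\tfrac12\}\lesssim M^2T\delta^2n,\quad\text{so this number is at most }\ka t_0n/16 .
\end{equation}
The remaining argument concerns only the process $y$. We first show that its late covariances hardly depend on its early history.

\begin{lemma}\label{lem:forget}
Let $t_0\le s\le T/32$. Let $\tilde y$ be the process driven by $B_{s+\cdot}-B_s$, which is independent of $\F_s$, and put $a_r=m_{s+r}-\tilde m_r$. Then, with $\J$ taken relative to $\tilde y$,
\[
\J_{T/4}(a)\lesssim\La\ka sn,\qquad\int_0^{T/8}r\,\E\|C_{s+r}-\tilde C_r\|^2dr\lesssim\La\ka sn .
\]
\end{lemma}
\begin{proof}
The process $\tilde y^a_r=y_{s+r}-y_s$ has the law of $y$, because Brownian bridges have stationary increments. Its drift $\nabla\Phi_r(\tilde y^a_r)$ in its own filtration is therefore the conditional expectation of $m_{s+r}$. So
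\[
2\J_{T/4}(a)=\int_0^{T/4}\big(\E|m_{s+r}|^2-\E|m_r|^2\big)dr\le\int_0^{T/2}\min(r,s)\,\E\|C_r\|^2dr .
\]
Now apply \eqref{hyp}, and then Lemma \ref{lem:J}(a).
\end{proof}

\subsection{Existence of slow frequencies}

\begin{lemma}\label{lem:a}
There is a constant $C_1$ such that, if $\la\ge2C_1\La$ and $t=\la^5t_0\le T/32$, then at least $\ka t_0n/16$ frequencies satisfy $|p|\le1/M$ and $1-\hat q_t(p)\le C_1\La/\la$.
\end{lemma}
\begin{proof}
Put $t_1=\la t_0$ and $b=\la^{-3}$. Take $\tilde y$ and $a$ from Lemma \ref{lem:forget} with $s=t_1$. For $r\le t_0$, let $\mathcal G_r$ be generated by $\F_r$ and the whole path $B_{t_1+\cdot}-B_{t_1}$. The process $a^r_s=\E[a_s\mid\mathcal G_r]$ is adapted in $s$. By \eqref{Jid}, Jensen's inequality and convexity,
\begin{equation}\label{ba}
\J_S(b\,a^r)\le b\,\J_S(a)\lesssim b\La\ka t_1n,\qquad S\le T/4 .
\end{equation}

Fix $S\in[t,2t]$. The $\mathcal G_r$-martingale $v_r=S^{-1}\int_0^Sa^r_s\,ds$ equals
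\[
m_r-S^{-1}\int_0^S\tilde m_s\,ds+\E[R\mid\mathcal G_r],\qquad R=S^{-1}\int_0^S(m_{t_1+s}-m_{t_1})\,ds .
\]
Write $dv_r=\Gamma_r\,dB_r$. Let $m'$ be the drift of the process driven by $B_{t_0+\cdot}-B_{t_0}$, and let $R'=S^{-1}\int_0^S(m'_{t_1-t_0+s}-m'_{t_1-t_0})\,ds$. Then $\E[R'\mid\mathcal G_r]$ does not depend on $r\le t_0$. So Lemma \ref{lem:forget} with $s=t_0$ gives
\begin{equation}\label{Gamma}
\int_0^{t_0}\E\|\Gamma_r-C_r\|^2dr\le\E|R-R'|^2\lesssim\La\ka t_0n/t_1=\La\ka n/\la .
\end{equation}

Apply It\^o's formula in $r$ to the bracket in \eqref{Jid}, with $Y=\tilde y_S/S$ and $\bar a=bv_r$. With $P_S^r=P_S(\tilde y_S+Sbv_r)$, we get from \eqref{ba}
\[
b^2S\int_0^{t_0}\E\tr\big((1-P^r_S)\Gamma_r\Gamma_r^{*}\big)dr\lesssim b\La\ka t_1n .
\]
Since $t_1/(bt)=1/\la$, this and \eqref{Gamma} show that
\[
\int_{t_0/2}^{t_0}\E\tr\big((1-P^r_S)C_r^2\big)dr\lesssim\La\ka n/\la .
\]

Now average over $S\in[t,2t]$ and replace $P^r_S$ by $\tilde P_S$. We have $\|C_r^2\|\le2\|C_r\|/t_0$. By Lemma \ref{lem:J}(b), \eqref{ba} and \eqref{hyp}, the error is at most a constant times
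\[
(b\La\ka t_1n)^{1/2}\,t_0^{-1}(t_0\ka n)^{1/2}=\La^{1/2}\ka n/\la .
\]
The matrix $\tilde P_S$ is independent of $C_r$. We conclude that
\[
\sum_p(1-\hat q_t(p))\,\omega(p)\lesssim\frac{\La\ka n}\la,\qquad\text{where}\quad\omega(p)=\frac1n\int_{t_0/2}^{t_0}\E|C_r\chi_p|^2dr .
\]
Here $\omega(p)\le1/t_0$, and $\sum_p\omega(p)\ge\ka n/4$ by \eqref{hyp}. By Markov's inequality, at least $\ka t_0n/8$ frequencies have $1-\hat q_t(p)\le C_1\La/\la$. It remains to discard those counted in \eqref{conf}.
\end{proof}

\subsection{Slow frequencies are almost periodic}

\begin{lemma}\label{lem:b}
Let $t_0\le s_0\le t\le T/32$ and $\pi_{s_0}(p)\ge\frac12$. Then for every $Z\subset G$,
\[
\sum_{z\in Z}q_t(z)\,|\chi_p(z)-1|\lesssim(s_0/t)^{1/2}+\La\,(\ka s_0|Z|)^{1/2}.
\]
\end{lemma}
\begin{proof}
Define an adapted vector by $v_{s_0}=\chi_p$ and $s\dot v_s=-(1-P_s)v_s$. By \eqref{sde}, both
\[
P_sv_s=v_s+s\dot v_s\qquad\text{and}\qquad s\langle v_s,(1-P_s)v_s\rangle+\int_{s_0}^s|r\dot v_r|^2dr
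\]
are martingales. The first shows that $\E v_t=c\chi_p$ with $c\ge\pi_{s_0}(p)\ge\frac12$. The second shows that
\begin{equation}\label{energy}
s\,\E\langle v_s,(1-P_s)v_s\rangle+\int_{s_0}^s\E|r\dot v_r|^2dr\le s_0n .
\end{equation}
In particular $\E|v_s-v_t|^2\le s_0n/t$ for $s\in[t,2t]$, and hence $\E\langle v_t,(1-\bar P_t)v_t\rangle\lesssim s_0n/t$.

Put $\Delta_s=\E[\bar P_t\mid\F_s]-\E\bar P_t$. We claim that $\E\|\Delta_s\|^2\lesssim\La\ka sn$ for $s_0\le s\le t$. For $s\ge t/2$ this follows from \eqref{hyp}. For $s\le t/2$, take $\tilde C$ from Lemma \ref{lem:forget}. On $\Hs$, the matrix $t^{-1}\int_t^{2t}r\tilde C_{r-s}\,dr$ is independent of $\F_s$, and its mean square distance from $\bar P_t$ is $\lesssim\La\ka sn$. This proves the claim.

For a matrix $R$ and a vector $u$, put
\[
\mathcal B(R,u)=\sum_{x\in G}\sum_{z\in Z}\epsilon(x,z)R(x,x+z)(u(x+z)-u(x)),
\]
where $|\epsilon(x,z)|=1$ and $\epsilon(x,z)(\chi_p(x+z)-\chi_p(x))\ge0$. By Cauchy--Schwarz, $|\mathcal B(R,u)|\le2|Z|^{1/2}\|R\|\,|u|$. By \eqref{P}, also $|\mathcal B(\bar P_t,u)|^2\le2n\langle u,(1-\bar P_t)u\rangle$. Since $\dot v_s$ is adapted,
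\[
cn\sum_{z\in Z}q_t(z)|\chi_p(z)-1|=\mathcal B(\E\bar P_t,\E v_t)=\E\mathcal B(\bar P_t,v_t)-\int_{s_0}^t\E\mathcal B(\Delta_s,\dot v_s)\,ds .
\]
The first term on the right is $\lesssim n(s_0/t)^{1/2}$. By \eqref{energy}, the second is
\[
\lesssim|Z|^{1/2}\Big(\int_{s_0}^t\La\ka n\,\frac{ds}s\Big)^{1/2}(s_0n)^{1/2}\le\La n(\ka s_0|Z|)^{1/2}.\qedhere
\]
\end{proof}

\subsection{Completing the proof}

The dimension enters through a discrete Brunn--Minkowski inequality (cf.\ \cite{GT}).

\begin{lemma}\label{lem:sumset}
Let $m$ be a power of two, and let $A$ be a set of frequencies with $|p|\le1/m$. Then the $m$-fold sumset satisfies $|mA|\ge m^d|A|-C_mL^{d-1}$.
\end{lemma}
\begin{proof}
There is no wrapping around the torus. So by iteration it suffices to show that $|A+B|\ge2^d\sqrt{|A||B|}-CR^{d-1}$ for $A,B\subset\Z^d\cap[-R,R]^d$. For $d=1$, use $|A+B|\ge|A|+|B|-1$ for nonempty sets. Integrating this bound over level sets gives, for finitely supported sequences $f_i,g_j\ge0$ with maximum $1$,
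\[
\sum\nolimits_k\max_{i+j=k}\sqrt{f_ig_j}\ge\sum f_i+\sum g_j-1 .
\]
By homogeneity, in general the left-hand side is at least $2\sqrt{\sum f\sum g}-\sqrt{\max f\max g}$. Apply this to the sizes of the slices of $A$ and $B$, and use induction on $d$.
\end{proof}

Below $m\le M$ and $|A|\ge\ka t_0n/16$. Since $L\ge C_*/(\ka t_0)$, the lemma then gives $|mA|\gtrsim m^3\ka t_0n$.

Let $M=32\la^5$, where $\la$ is a large power of two, and let $t=\la^5t_0$. Take the set $A$ of Lemma \ref{lem:a}. The function $(1-\hat q_t)^{1/2}$ is subadditive. So $\hat q_t\ge\frac12$ on $mA$ for some $m\asymp(\la/\La)^{1/2}$, and
\[
\varrho:=|mA|/n\gtrsim(\la/\La)^{3/2}\ka t_0 .
\]
The average $F$ of $\chi_p$ over $p\in mA$ satisfies $|F|\le1$, $\sum_z|F(z)|^2=1/\varrho$ and $\sum_zq_t(z)F(z)\ge\frac12$. By Cauchy--Schwarz, the sites with $q_t<\varrho/16$ contribute at most $\frac14$ to the last sum. Hence $\{q_t\ge\varrho/16\}$ has $q_t$-mass at least $\frac14$.

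On the other hand, $\sum_zq_t(z)^2\lesssim\ka t$ by \eqref{hyp}. So $\{q_t>C\ka t\}$ has mass at most $\frac18$ for a suitable $C$. There are $O(\La)$ dyadic levels in between. We thus find $\ell$ and $Z=\{\ell\le q_t<2\ell\}$ with
\begin{equation}\label{ell}
(\la/\La)^{3/2}\ka t_0\lesssim\ell\lesssim\ka t,\qquad1/\La\lesssim\ell|Z|\le1 .
\end{equation}

Apply Lemma \ref{lem:a} again, with $2C_1\La$ in place of $\la$. As $\pi_s$ is nondecreasing, we get a set $A'$ of at least $\ka t_0n/16$ frequencies with $|p|\le1/M$ and $\pi_{s_0}(p)\ge\frac12$, where $s_0\asymp\La^5t_0$. By Lemma \ref{lem:b} and \eqref{ell},
\[
|Z|^{-1}\sum_{z\in Z}|\chi_p(z)-1|\lesssim\La^2(\ka s_0/\ell)^{1/2},\qquad p\in A' .
\]
The right-hand side is small when $\la$ is large, and the left-hand side is subadditive in $p$. Hence for some $m\asymp\La^{-2}(\ell/\ka s_0)^{1/2}$, the average of $\chi_p$ over $Z$ has modulus at least $\frac12$ for all $p\in mA'$. By Parseval's identity,
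\[
\La^{-6}(\ell/\ka s_0)^{3/2}\ka t_0n\lesssim|mA'|\le4n/|Z|\lesssim\La\ell n .
\]
This gives $\ell\lesssim\La^{29}\ka t_0$. As $\La\asymp\log\la$, it contradicts \eqref{ell} for large $\la$. Proposition \ref{prop:convex} is proved.

\section{Strict submodularity}\label{sec:strict}

\subsection{Formulation of the result}

We return to height functions. In \S\S\ref{sec:strict}--\ref{sec:order} we fix $\ep\in(0,\frac1{100}]$ and $\theta\in(0,1]$, and assume that
\begin{equation}\label{Htheta}
\vv(r)\lesssim r^\theta .
\end{equation}
This holds for $\theta=1$ by Lemma \ref{lem:apriori}. The scale $w$ is a large power of two, and
\[
\sigma=w^{\theta/2},\qquad\rho=w^{\theta/2+\ep},\qquad\gamma=\exp(-w^{1+\theta+5\ep}).
\]
Let $X=\ph+N$, where the $N_x$ are independent with density proportional to $e^{-u}$,
\[
u(t)=t^2/\sigma^2+e^{t-100\rho}+e^{-t-100\rho}.
\]
They are centered and subgaussian at scale $\sigma$. Modulo integer constants, $X$ has density proportional to $e^{-U^0}$, where
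\[
U^0(X)=-\log\sum\nolimits_h\exp\Big(-H(h)-\sum\nolimits_xu(\ph_x-X_x)\Big)
\]
and $h_0$ is now free in the sum. Note that
\begin{equation}\label{sym}
U^0(X+1)=U^0(X),\qquad U^0(\tau_vX+\al\cdot v)=U^0(X)\quad(v\in\Z^d).
\end{equation}
Let $\Q(X)=\frac12\sum(X_x-X_y)^2$, summed over unordered pairs with $0<|x-y|\le w$.

\begin{proposition}\label{prop:strict}
There is a smooth function $W\ge0$, invariant under translations and under adding constants, such that $\E W(X)\le w^{-10}n$ for large $L$, and $U^0+t(W-\Q)$ is submodular for all $0\le t\le\gamma$.
\end{proposition}

\subsection{Good configurations}

Given a site $x$, put $\rho_a=\rho(1+|a-x|/w)$. We call $X\in\R^G$ \emph{good at $x$} if $|X_a-X_x|\le26\rho_a$ for all $a$.

\begin{lemma}\label{lem:surgery}
The function $U^0$ is submodular. If $X$ is good at $x$ and $0<|y-x|\le w$, then $-\partial_x\partial_yU^0(X)\ge\gamma$.
\end{lemma}
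\begin{proof}
Let $\Pp_X$ be the law of $h$ with weights the summands in $U^0(X)$. For $x\ne y$, the derivative $-\partial_x\partial_yU^0$ is the covariance of $u'(\ph_x-X_x)$ and $u'(\ph_y-X_y)$ under $\Pp_X$. It is nonnegative by FKG. Now let $X$ be good at $x$.

We use the following observation. Let $g$ be a height function with bounded bond energies, and let $S$ be a union of components of $\{h>g\}$, or of $\{h<g\}$, in the graph of bonds. Exchanging $h$ and $g$ on $S$ does not increase $H(h)+H(g)$. Since the $V_e$ are bounded below, \emph{replacing $h$ by $g$ on $S$ raises $H(h)$ by at most $C|S|$}. As $\al$ is admissible, we may take for $g$ the rounding of $\al\cdot a$ plus any function on $G$ with a small enough Lipschitz constant.

{\bf1.} (confinement) Take $g_a=\lceil\al\cdot a+X_x+200\rho_a\rceil$. Lowering $h_a>g_a$ to $g_a$ decreases $u(\ph_a-X_a)$ by at least $\rho(h_a-g_a)$. Summing over the component $S$ of $a$ in $\{h>g\}$, and over the values of $h$ on $S$, gives
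\[
\Pp_X(h_a>g_a)\le\sum_{S\ni a\text{ connected}}\Big(e^C\sum_{k\ge1}e^{-\rho k}\Big)^{|S|}\lesssim e^{-\rho}.
\]
The same holds from below. So the event $\Omega$ that $|\ph_a-X_x|\le601\rho$ for all $|a-x|\le2w$ has probability at least $\frac12$.

{\bf2.} (surgery) Let $\Gamma$ be a shortest nearest-neighbor path from $x$ to $y$. For a fixed integer $j$, let $\Omega_j$ be the event that $h_a=\lfloor\al\cdot a+X_x\rfloor+j$ on $\Gamma$. We claim that
\begin{equation}\label{omegaj}
\Pp_X(\Omega_j)\ge\exp(-Cw^{1+\theta+4\ep}).
\end{equation}
Let $d=3$, and put $g_a^\pm=\lfloor\al\cdot a+X_x\pm c\dist(a,\Gamma)\rfloor+j$ with $c>0$ small. For $h\in\Omega$, truncate $h$ from above by $g^+$ and then from below by $g^-$, in the cube $|a-x|\le2w$. The result lies in $\Omega_j$. Changes occur only within distance $C\rho$ of $\Gamma$, hence at $O(w\rho^2)$ sites, and the observation above shows that $H$ grows by $O(w\rho^2)$.

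Each new value lies between the old one and $\lfloor\al\cdot a+X_x\rfloor+j$. At the latter value $|\ph_a-X_a|\le79\rho$. So by convexity each term $u$ grows by $O(w^{2\ep})$. The map has at most $(C\rho)^{Cw\rho^2}$ preimages of each configuration. This proves \eqref{omegaj} for $d=3$. If instead $V_e(k)\le C(1+k^2)$, we change $h$ on $\Gamma$ only. Each affected bond then has energy $O(\rho^2)$, and the same bound follows.

{\bf3.} (cluster swapping \cite{Sh}) Take independent samples $h,h'$ of $\Pp_X$, and condition on all the unordered pairs $\{h_a,h_a'\}$. The signs $\varsigma_a$ of the nonzero differences $h_a-h'_a$ then form a ferromagnetic Ising model without field. The coupling on a bond is half the energy gained by aligning its two signs. Since $u''\ge2/\sigma^2$, our covariance is at least
\[
\sigma^{-4}\,\E\big[1_{h_x\ne h'_x}1_{h_y\ne h'_y}\langle\varsigma_x\varsigma_y\rangle\big].
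\]
If $h\in\Omega_0$ and $h'\in\Omega_j$, the coupling on a bond of $\Gamma$ is $\frac12(V_e(k+j)+V_e(k-j))-V_e(k)$, with $k$ bounded. It is at least $1$ for a large fixed $j$. By Griffiths' inequality, $\langle\varsigma_x\varsigma_y\rangle\ge(\tanh1)^{dw}$ in this case. Now \eqref{omegaj} gives the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:strict}}

Fix $x,y$ with $0<|x-y|\le w$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-5]$ and to $1$ on $[5,\infty)$, with $\chi'\ge\frac1{20}$ on $[-4,4]$. For $a\ne x,y$, put
\[
T_a(X)=\int_\R\chi\Big(\frac{X_a-c}{\rho_a}-20\Big)\Big[1-\chi\Big(\frac{X_x-c}\rho\Big)\chi\Big(\frac{X_y-c}\rho\Big)\Big]dc .
\]
Differentiation shows that $T_a$ is submodular. Moreover,
\[
0\le T_a(X)\le(X_a-\min(X_x,X_y)-10\rho_a)_+ .
\]
If $|X_x-X_y|\le3\rho$ and $X_a-X_x\ge26\rho_a$, then the range $|c-X_x|\le\rho$ shows that $-\partial_x\partial_yT_a\ge1/(200\rho)$.

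Let $b$ be a smooth even function vanishing on $[-2\rho,2\rho]$, with $0\le b''\le1$ everywhere and $b''=1$ outside $[-3\rho,3\rho]$. The function
\[
W_{xy}(X)=b(X_x-X_y)+200\rho\sum\nolimits_{a\ne x,y}\big(T_a(X)+T_a(-X)\big)
\]
is submodular, and $-\partial_x\partial_yW_{xy}\ge1$ whenever $X$ is not good at $x$. Let $W$ be the sum of the $W_{xy}$ over ordered pairs. By Lemma \ref{lem:surgery}, $U^0+t(W-\Q)$ is submodular for $0\le t\le\gamma$.

It remains to bound the mean. By \eqref{Htheta} and log-concavity,
\[
\limsup_L\E T_a(\pm X)\lesssim\rho_a\exp\big(-cw^\ep(1+|a-x|/w)^{1/2}\big),
\]
and the term $b$ is bounded similarly. The uniform bound of Lemma \ref{lem:apriori} allows dominated convergence in the sum over $a$. So $\limsup_L\E W/n$ decays faster than any power of $w$. \qed

\section{Fluctuations of block averages}\label{sec:blocks}

\subsection{Comparison with a convex potential}

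We apply \S\ref{sec:convex} to $\zeta=(A_wX)^\circ$. Put $\delta_w=w^{-(2-\theta)/3}$. The field $(\tau_{e_i}-1)A_wX$ is $w^{-1}$ times an average of translates of $(\tau_{we_i}-1)X$. Hence
\begin{equation}\label{grad}
\nn{(\tau_v-1)A_wX}\lesssim|v|\,w^{\theta/2-1},
\end{equation}
and the same bound holds for $\ph$.

\begin{lemma}\label{lem:convexify}
For $T\le\gamma$ and large $L$, conditions (i) and (ii) of Proposition \ref{prop:convex} hold with $\delta=C\delta_w$, where $C$ does not depend on $T$.
\end{lemma}
\begin{proof}
Condition (ii) follows from \eqref{grad}. For (i), define
\begin{gather*}
U^1(Y)=-\log\int_{\R^G}\exp\Big(-U^0(X)-TW(X)-\tfrac T2|Y-A_wX|^2\Big)dX,\\
U(Y)=\int_0^1U^1(Y+c)\,dc .
\end{gather*}
The function $\Q(X)+\frac12|A_wX|^2$ is submodular. So by Proposition \ref{prop:strict} the density of $X$ in this integral satisfies FKG. The Hessian of $U^1$ is $T-T^2\mathrm{Cov}(A_wX)$, so $U^1$ is submodular and $\nabla^2U^1\le T$. It also has the symmetries \eqref{sym}. Therefore $U$ is invariant under translations and under all constant shifts. By Jensen's inequality, $\int e^{-U}\le\int e^{-U^1}<\infty$ on $\R^G$ modulo integer constants. Thus $U$ is a convex potential of level $T$.

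On this quotient, let $\mu$ and $\mu^1$ be the probability measures proportional to $e^{-U}$ and $e^{-U^1}$. Let $\nu_c$ be the law of $A_wX+c+T^{-1/2}\xi$, with $\xi$ standard Gaussian. The inequality between the normalizing constants gives
\[
\Ent(\nu_0\mid\mu)\le\int_0^1\Ent(\nu_c\mid\mu^1)\,dc .
\]
Let $R=w^{(2-\theta)/6}$. By Lemma \ref{lem:dense}, for each $c$ there is $|v|\le R$ with $c+\al\cdot v\equiv c'$ modulo $1$ and $|c'|\lesssim R^{-2}$. By \eqref{sym}, $\nu_c$ is also the law of $A_w\tau_vX+c'+T^{-1/2}\xi$.

The measure $\mu^1$ is the law of $A_wX+T^{-1/2}\xi$ when the law of $X$ is reweighted by $e^{-TW}$. Comparing the two joint laws with $X$, we obtain
\begin{align*}
\Ent(\nu_c\mid\mu^1)&\le T\,\E W+\tfrac T2\E|(\tau_v-1)A_wX+c'|^2\\
&\lesssim Tn\,(w^{-10}+R^2w^{\theta-2}+R^{-4})\lesssim T\delta_w^2n .
\end{align*}
Projecting onto $\Hs$ does not increase the relative entropy, and gives (i).
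\end{proof}

\subsection{The variance revealed at one scale}

Let $s_w$ be the largest power of two below $\exp(-w^{1+\theta+6\ep})$, and let $t_w=s_w^2$.

Estimate $\zeta$ by $A_ry^\zeta_s/s$ with $r=\lceil s^{-1/4}\rceil$, or by $0$ if $r\ge L$. Lemma \ref{lem:apriori} shows that, uniformly in $L$,
\begin{equation}\label{crude}
n^{-1}\E|\zeta-m_s^\zeta|^2\lesssim s^{-1/4},\qquad s\le\gamma .
\end{equation}
The same bound holds for the observation of $\ph^\circ$.

\begin{lemma}\label{lem:k}
We have $\bar\kk(s):=\limsup_L\kk(s)\lesssim\delta_w^2$ for all $s\le s_w$.
\end{lemma}
\begin{proof}
Define $b>0$ by $M^b=\frac32$. For $\eta>0$ and a large constant $C$, put
\[
g(s)=C\delta_w^2+C\gamma^{-1/4}(s/\gamma)^b+\eta s^{-1/2}.
\]
By \eqref{crude}, $F=\sup_{s\le\gamma}\bar\kk(s)/g(s)$ is finite, and $\bar\kk\le g$ on $[\gamma/M,\gamma]$. Suppose that $F>1$, and let $t_0\le\gamma/M$. We have $g(s)\le\frac32g(t_0)$ on $[t_0,Mt_0]$, and $g(s)\le(t_0/s)^{1/2}g(t_0)$ for $s\le t_0$. So condition (iii) of Proposition \ref{prop:convex} holds for large $L$ with $\ka=1.6Fg(t_0)$; the tail of the sum is controlled by \eqref{crude}.

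By Lemma \ref{lem:convexify} and that proposition, $\bar\kk(t_0)\le0.8Fg(t_0)$. This contradicts the definition of $F$. Hence $F\le1$, and we let $\eta\to0$. The middle term of $g$ is at most $\delta_w^2$ for $s\le s_w$.
\end{proof}

\subsection{Summing over scales}

To compare different values of $w$, we use the observation $\xi_t=\sqrt t\,\ph^\circ+\xi$, where $\xi$ is standard Gaussian in $\Hs$. Put
\[
\Delta(w,t)=\nn{A_w\ph^\circ-\E[A_w\ph^\circ\mid\xi_t]} .
\]
The estimator $A_w\xi_t/\sqrt t$ shows that $\Delta(w,t)\le(tw^d)^{-1/2}$.

Recall that twice the mutual information in a Gaussian observation is the time integral of the mean square estimation error \cite{GSV}. So \eqref{crude} for $\ph^\circ$ gives
\begin{equation}\label{info}
I(\ph;\xi_{t_w})\lesssim t_w^{3/4}n .
\end{equation}

\begin{proposition}\label{prop:chain}
For powers of two $w'\ge w$ and $t\le t_w$,
\[
\Delta(w',t)\le\Delta(w',t_w)+C\delta_w\sqrt{\log(1/t)} .
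\]
\end{proposition}
\begin{proof}
Write $A_{w'}=A'A_w$ with $A'$ an averaging operator, and let $F=A'\zeta$. Then $\nn{F-A_{w'}\ph^\circ}\lesssim\sigma w^{-d/2}\le\delta_w$. The observation $y_t^\zeta$ can be generated from $\xi_t$ by applying $\sqrt tA_w$ and adding independent noise. Thus
\[
\Delta(w',t)\le\nn{F-A'm_t^\zeta}+C\delta_w\le\nn{F-A'm^\zeta_{s_w}}+C\delta_w\sqrt{\log(1/t)},
\]
where the second step uses Lemma \ref{lem:k} and the orthogonality of martingale increments.

Now take the noise in $\xi_{t_w}$ independent of $X$ and $y^\zeta$. The formula of \cite{GSV}, with and without conditioning on $\xi_{t_w}$, gives
\[
\int_0^{s_w}\E\big|\E[\zeta\mid y_r^\zeta,\xi_{t_w}]-m_r^\zeta\big|^2dr=2I(\xi_{t_w};y^\zeta_{s_w})\le2I(\xi_{t_w};\ph).
\]
By \eqref{info}, the integrand is $\lesssim s_w^{1/2}n$ at some $r\le s_w$. At that time $A'm^\zeta_r$ estimates $F$ at least as well as $\E[F\mid\xi_{t_w}]$ does, up to this error. The estimator $A'm^\zeta_{s_w}$ is better still. Hence $\nn{F-A'm^\zeta_{s_w}}\le\Delta(w',t_w)+C\delta_w$.
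\end{proof}

Put $q=(5\theta-1)/3$. Then $\delta_w^2\log(1/t_{2w})\lesssim w^{q+6\ep}$. Iterating the proposition over powers of two gives, for large $w_0\le w$,
\begin{equation}\label{sum}
\Delta(w,t_w)\lesssim(t_{w_0}w^d)^{-1/2}+\sum\nolimits_{w_0\le2^j<w}2^{j(q+6\ep)/2}.
\end{equation}

\section{Ordering of two surfaces}\label{sec:order}

\subsection{Formulation of the result}

Keep the normalization $h_0=0$. Let $J=(\xi_{t_w},\sum_x\ph_x)$ and $\psi=\E[\ph\mid J]$. The second component of $J$ has entropy $O(\log L)$. So \eqref{info} also holds with $J$ in place of $\xi_{t_w}$, for large $L$. For every power of two $b$,
\begin{equation}\label{psi}
\nn{A_b(\ph-\psi)}\le\Delta(b,t_w).
\end{equation}

For $a,b\in\R$, let $g(a,b)=(a-b)^2-(f(a)-f(b))^2$, with $f$ as in Lemma \ref{lem:fold}. The function $f$ is $1$-Lipschitz, takes values in $[0,1]$, and is symmetric about each integer. Hence
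\begin{equation}\label{g}
g(a,b)\ge(a-b)^2-1,\qquad g(a,b)\ge4(a-k)_+(k-b)_+\quad(k\in\Z).
\end{equation}
Tildes now denote an independent copy of $(\ph,X,J,\psi)$.

\begin{proposition}\label{prop:order}
Fix $v\in\Z^d$, and let $X'=\tau_v\tilde X+\al\cdot v$. The conditional laws of $X$ and $X'$ given $(J,\tilde J)$ can be coupled so that $D=X-X'$ satisfies
\[
\limsup_L\ n^{-1}\sum\nolimits_x\E\,g(D_x,D_{x+z})\lesssim w^{-10}\qquad\text{for all }|z|\le w .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:order}}

Condition on $\mathbf J=(J,\tilde J)$, order the sites, and use the Knothe coupling. That is, take independent uniform variables $\omega_i$. Let $X_i$ and $X_i'$ be the $\omega_i$-quantiles of their respective conditional laws given the preceding coordinates. Let $(Z,Z')$ be the folding of $(X,X')$.

Locally $(Z_i,Z_i')$ equals $(X_i-k,X_i'+k)$ or $(X_i'+k,X_i-k)$ with $k\in\Z$. So, given the preceding $\omega$'s, both $Z_i$ and $Z_i'$ are increasing in $\omega_i$, and the product of their derivatives equals that of $X_i$ and $X'_i$ almost everywhere. The entropy of an increasing function of a uniform variable is the mean logarithm of its derivative. Since conditioning reduces entropy, the chain rule gives
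\begin{equation}\label{knothe}
\hh(Z)+\hh(Z')\ge\hh(X\mid\mathbf J)+\hh(X'\mid\mathbf J)=\hh(X)+\hh(X')-2I(X;J).
\end{equation}

Let $\mathcal Z$ be the integral of $e^{-U^0}$ modulo integer constants. By \eqref{sym}, the densities of $X$ and $X'$ on $\R^G$ are at most $e^{-U^0}/\mathcal Z$. Thus $\E U^0(X)-\hh(X)\le-\log\mathcal Z$, and the same holds for $X'$.

Next compare the law of $Z$ with the measure $e^{-U^0(Z)-|Z_0|}dZ$, whose total mass is at most $C\mathcal Z$. Since $\E|Z_0|$ is bounded in $L$, we get $\E U^0(Z)-\hh(Z)\ge-\log\mathcal Z-o(n)$, and the same for $Z'$. Together with \eqref{knothe}, this shows that
\[
\E\big[U^0(X)+U^0(X')-U^0(Z)-U^0(Z')\big]\le2I(X;J)+o(n)\lesssim t_w^{3/4}n .
\]

Apply Lemma \ref{lem:fold} to $U^0+\gamma(W-\Q)$. As $W\ge0$, we obtain
\[
\E\big[\Q(X)+\Q(X')-\Q(Z)-\Q(Z')\big]\lesssim\gamma^{-1}t_w^{3/4}n+\E W(X)\lesssim w^{-10}n .
\]
By the parallelogram identity, the bracket equals $\frac14\sum g(D_x,D_y)$, summed over the pairs in $\Q$. All terms are nonnegative, and the proposition follows. \qed

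\section{Proofs of the main results}

\subsection{Subpolynomial fluctuations}

\begin{lemma}\label{lem:subpoly}
The bound \eqref{Htheta} holds for every $\theta>0$.
\end{lemma}
\begin{proof}
Assume it for some $\theta\in(0,1]$, and apply Proposition \ref{prop:order} with $v=0$. We have $\E[D\mid\mathbf J]=\psi-\tilde\psi$. So \eqref{g} and Jensen's inequality give $\nn{(\tau_z-1)(\psi-\tilde\psi)}\lesssim1$ for $|z|\le w$. The increments of $\psi$ and $\tilde\psi$ are independent and centered. Hence $\nn{(\tau_z-1)\psi}\lesssim r/w$ whenever $|z|\le r$ and $r\ge w$.

Let $p=\max(\theta,q)+7\ep$. By \eqref{psi}, and \eqref{sum} with $w_0$ fixed, for such $z$ we have
\[
\nn{(\tau_z-1)\ph}\le2\nn{\ph-A_w\ph}+2\nn{A_w(\ph-\psi)}+\nn{(\tau_z-1)\psi}\lesssim w^{p/2}+r/w .
\]
Taking $w\asymp r^{2/(2+p)}$ gives $\vv(r)\lesssim r^{2p/(2+p)}$.

Let $\theta_*$ be the infimum of the exponents for which \eqref{Htheta} holds. Letting $\theta$ decrease to $\theta_*$ and $\ep$ to $0$, we find that
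\[
\theta_*\le\max\Big(\frac{2\theta_*}{2+\theta_*},\ \frac{2(5\theta_*-1)}{5(\theta_*+1)}\Big).
\]
The second entry is less than $\theta_*$, because $5\theta^2-5\theta+2>0$ for all $\theta$. Hence $\theta_*=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Take $\theta=\ep=\frac1{100}$. Let $w'$ be the largest power of two below $w^{7/6}$, and put $\eta=(\log w)^{-1/40}$.

We have $q+6\ep<-\frac14$. So \eqref{sum} with $w_0\asymp(\log w)^{1/2}$ gives $\Delta(w,t_w)\lesssim\eta^2$. Moreover $\delta_w\sqrt{\log(1/t_{w'})}\lesssim w^{-1/30}$. By Proposition \ref{prop:chain},
\[
\Delta(w',t_{w'})\le\Delta(w,t_{w'})\lesssim\eta^2 .
\]
We use \S\ref{sec:order} at the scale $w'$. Put $F=A_w(\psi-\tilde\psi)$ and $F'=A_{w'}(\psi-\tilde\psi)$.

By Lemma \ref{lem:dense}, there is a set $\mathcal V$ of $O(1/\eta)$ vectors with $|v|\lesssim\eta^{-1/2}$ such that $\{\al\cdot v\colon v\in\mathcal V\}+\Z$ meets every interval of length $\eta$. For $v\in\mathcal V$, take the coupling of Proposition \ref{prop:order}. By \eqref{psi}, \eqref{grad} for $\ph$, and the independence of the noise,
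\begin{equation}\label{approx}
\nn{A_wD-(F-\al\cdot v)}+\nn{A_{w'}D-(F'-\al\cdot v)}\lesssim\eta^2 .
\end{equation}

Let $x$ be a uniformly random site. Let $E_v$ be the event that, for some integer $k$, the values $F_x$ and $F'_x$ lie on opposite sides of $\al\cdot v+k$, both at distance at least $2\eta$ from it. This event depends only on $(\mathbf J,x)$, and not on the coupling.

Suppose that $E_v$ holds and that both errors in \eqref{approx} are less than $\eta$ at $x$. Then $(A_wD)_x$ and $(A_{w'}D)_x$ lie on opposite sides of $k$, at distance at least $\eta$. By \eqref{g} and Jensen's inequality, the average of $g(D_a,D_b)$ over $a\in x+[0,w)^d$ and $b\in x+[0,w')^d$ is then at least $4\eta^2$. So Markov's inequality gives
\[
\limsup_L\Pp(E_v)\lesssim(\eta^4+w^{-10})/\eta^2\lesssim\eta^2 .
\]

If $|F_x-F'_x|>5\eta$, then some $E_v$ occurs. Put $\phi=\ph-\tilde\ph$. A union bound over $\mathcal V$, the estimate \eqref{psi}, and the translation invariance of increments give, for every site $x$,
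\begin{equation}\label{tele}
\limsup_L\Pp\big(|(A_w\phi)_x-(A_{w'}\phi)_x|>6\eta\big)\lesssim\eta .
\end{equation}

Now let $w_{j+1}=w_j'$, with corresponding numbers $\eta_j$. These decrease geometrically. Fix $w_1$ so large that $\sum_j\eta_j\le1$ and the bounds \eqref{tele} sum to less than $\frac1{10}$. The variance of $\phi_x-(A_{w_1}\phi)_x$ is bounded. For fixed $z$, the bound \eqref{grad} shows that $\nn{(\tau_z-1)A_{w_j}\phi}\to0$ as $j\to\infty$. Telescoping at the sites $0$ and $z$, we find a constant $C$, independent of $z$, such that
\[
\Pp\big(|(h_z-h_0)-(\tilde h_z-\tilde h_0)|\le C\big)\ge\tfrac12\qquad\text{for all large }L .
\]
Therefore $h_z-h_0$ has an atom of mass at least $1/(4C+2)$. Its law is log-concave, so its variance is bounded by a constant independent of $z$. Its mean is $\al_L\cdot z$, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:2}}

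Take a subsequential limit of the gradients under $\Pp_L$. It is a translation invariant gradient Gibbs measure. By Theorem \ref{thm:1}, the cocycle $b_z=h_z-h_0-\al\cdot z$ is bounded in $L^2$. A weak limit point $\mathsf f$ of the averages of $-b_z$ over growing cubes satisfies
\begin{equation}\label{cob}
b_z=\mathsf f\circ\tau_z-\mathsf f,\qquad z\in\Z^d .
\end{equation}
Almost every ergodic component is a gradient Gibbs measure \cite{Sh} under which $\mathsf f\in L^2$ and \eqref{cob} holds. Fix such a component, and subtract a constant so that $\E\mathsf f=0$. Its slope is $\al$, because $\E b_z=0$.

By the ergodic theorem, the averages of $h_z-\al\cdot z$ over growing cubes converge almost surely to $c(h)=h_0-\mathsf f$. This limit is unaffected by changing finitely many heights, and $c(h+1)=c(h)+1$. Choose the additive integer constant in $h$ so that $c(h)\in[0,1)$. Resampling in a finite set preserves this choice, so we obtain a Gibbs measure on height functions. Under it, $h_z-\al\cdot z=\mathsf f\circ\tau_z+c(h)$ is bounded in $L^2$.

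Finally, $h_z-h_0$ is an integer. So \eqref{cob} shows that $e^{-2\pi\mathrm im\mathsf f}$ is an eigenfunction of the translations, with eigenvalue $e^{2\pi\mathrm im\al\cdot z}$. Indicators of finite patterns span a dense subspace of $L^2$, so one of them is not orthogonal to this eigenfunction. Its spectral measure has an atom at $2\pi m\al$. \qed

\end{document}
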